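\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\I}{\mathbb I}
\newcommand{\wI}{\I_\circ}
\newcommand{\bI}{\I_\bullet}
\newcommand{\bw}{w_\bullet}
\newcommand{\U}{\mathbf U}
\newcommand{\Ui}{\mathbf U^\imath}
\newcommand{\cO}{\mathcal O}
\newcommand{\ii}{\mathbf i}
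\newcommand{\vs}{\varsigma}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Complete reducibility for $\imath$quantum groups]{Complete reducibility for $\imath$quantum groups of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Satake diagrams of finite type for which every finite-dimensional module over the $\imath$quantum group is semisimple. The fixed-point subalgebra $\fk$ has to be semisimple. This condition is also sufficient, except in types BI and FI, where we construct non-semisimple modules. Whenever complete reducibility holds, we classify the simple modules in terms of simple $\fk$-modules. The main tool is the recursion for root vectors in $\imath$quantum groups, which we read as a constraint on eigenvalues.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
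\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\g$ be a finite-dimensional complex simple Lie algebra. The finite-dimensional modules over the quantum group $\U=\U_q(\g)$ are semisimple, and the simple ones are classified, up to signs, by dominant weights. Now let $\fk\subset\g$ be the fixed-point subalgebra of an involution. Letzter's $\imath$quantum group $\Ui\subset\U$ is a coideal subalgebra which deforms $U(\fk)$ \cite{Le02,Ko14}. Its finite-dimensional modules are much less understood, since $\Ui$ has no evident triangular decomposition; see \cite{Le19} for a construction of Cartan subalgebras.

In type AI, where $\fk=\mathfrak{so}_n$, Iorgov and Klimyk \cite{IK05} proved complete reducibility and classified the simple modules; see also \cite{We20}. Besides the deformations of simple $\fk$-modules there is a \emph{nonclassical} series, which has no limit at $q=1$. This series appears in recent work on webs \cite{BER26}. Classification theorems were obtained by Molev \cite{Mo06} in type AII, by Watanabe \cite{Wa21} for classical weight modules in types AI--AIII, and by Kolb and Stephens \cite{KS24} in type DII.

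The results available for all types concern special classes of modules. These include restrictions of $\U$-modules \cite{Le00}, integrable modules \cite{Wa24}, and modules over a formal deformation parameter \cite{DNTY23}. Roots of unity are treated in \cite{SZ26}.

\subsection{Goal}
The goal of this paper is to decide, for every Satake diagram of finite type, whether Weyl's complete reducibility theorem holds for $\Ui$, and to classify the simple modules when it does. The parameter $q$ is an indeterminate. We make no assumption on the modules other than finite dimension.

A center in $\fk$ is an obvious obstruction, and one may expect it to be the only one. We will show that there are exactly two further exceptions.

\subsection{Motivation}
Our starting point is Zhang's construction of relative braid group symmetries \cite{Zh23}. Call a white vertex $i$ \emph{split} if it is fixed by the diagram involution and has no black neighbor. For such a vertex, \cite{Zh23} defines root vectors $b_{i,j;m}$ by a three-term recursion in $m$. Each root vector is a sum of two halves obeying the same recursion. Each half is matched with one of Lusztig's root vectors, in one case by conjugation with a quasi $K$-matrix. The argument is the same for every rank two Satake diagram containing $i$.

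We observe that this recursion computes a tridiagonal determinant. It therefore tells us how every generator of $\Ui$ moves the eigenvalues of $B_i$ on an arbitrary module. Eigenvalue shifts of this kind were studied in quasi-split settings in \cite{Te18,CKY21}; the halves make them available in the presence of black vertices.

A parity argument then leaves two possibilities for the eigenvalues. If they are regular at $q=1$, the module can be specialized. If they are not, we try to exchange $q$ and $-q$. This works unless the diagram has a double edge, and the exceptions BI and FI arise there.

\subsection{Main results}

\subsubsection{Complete reducibility}
We use Cartan's labels. Type BI stands for $\mathfrak{so}_p\oplus\mathfrak{so}_{2n+1-p}\subset\mathfrak{so}_{2n+1}$ with $2\le p\le n$, and FI is the split type $F_4$.

\begin{mainthm}[Theorem~\ref{thm:A}]\label{A}
All finite-dimensional $\Ui$-modules are semisimple if and only if $\fk$ is semisimple and the Satake diagram is not of type {\rm BI} or {\rm FI}.
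\end{mainthm}

Thus complete reducibility holds in types AII, BII, CII, DII, EI, EII, EIV, EV, EVI, EVIII, EIX, FII and G, and in types AI and DI when $\fk$ has no center. In type FI it fails already for a module of dimension $26$.

\subsubsection{Classical modules}
The notion of a classical module is given in Definition~\ref{def:cl}. It is a condition on the eigenvalues of the generators only.

\begin{mainthm}[Theorem~\ref{thm:B}]\label{B}
Let $\fk$ be semisimple, with types {\rm BI} and {\rm FI} allowed. Classical modules are semisimple. Specialization at $q=1$ is a dimension-preserving bijection from the simple classical modules to the finite-dimensional simple $\fk$-modules.
\end{mainthm}

Write $L(\lambda)$ for the simple classical module corresponding to the highest weight $\lambda$ of $\fk$.

\subsubsection{Classification of simple modules}
Call two modules \emph{equivalent} if they differ by an automorphism of $\Ui$ which rescales the generators. Call $\lambda$ \emph{genuine} if some split generator $B_i$ has a half-odd eigenvalue on the simple $\fk$-module of highest weight $\lambda$. In Section~\ref{sec:noncl} we attach a simple nonclassical module $L^\flat(\lambda)$ to each genuine $\lambda$.

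\begin{mainthm}[Theorem~\ref{thm:C}]\label{C}
Suppose that the conditions of Theorem~\ref{A} hold. Every finite-dimensional simple $\Ui$-module is equivalent either to some $L(\lambda)$ or to some $L^\flat(\lambda)$ with $\lambda$ genuine, and not to both. Moreover, $L^\flat(\lambda)$ and $L^\flat(\mu)$ are equivalent if and only if $L(\lambda)$ and $L(\mu)$ are.
\end{mainthm}

\subsection{Scope}
We do not classify all simple modules when $\fk$ has a center, nor those outside Theorem~\ref{B} in types BI and FI. In type AI our results recover the generic case of \cite{IK05}, which also allows numerical values of $q$.

Three further ingredients have precedents. Lifting modules by Whitehead's lemma is standard, and is used for $\Ui$ in \cite{DNTY23}. The passage from $q$ to $-q$ is modelled on the twistors of \cite{CFLW14} and on the relation between spin modules and nonclassical modules in \cite{We20b}. The characters in Lemma~\ref{lem:char} are of the kind found for generalized $q$-Onsager algebras in \cite{BB10}.

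\subsection{Organization}
Section~\ref{sec:pre} fixes notation and reviews specialization. In Section~\ref{sec:main} we state the main theorems and reduce them to the results of the later sections. Section~\ref{sec:eig} derives the constraints on eigenvalues from root vectors. Sections~\ref{sec:cl} and \ref{sec:noncl} treat classical and nonclassical modules, respectively. The non-semisimple modules are constructed in Section~\ref{sec:fail}.

\section{Preliminaries}\label{sec:pre}

\subsection{Quantum groups}
Let $\F$ be the algebraic closure of $\C(q)$, and set $\ii=\sqrt{-1}$ and $\hbar=q-1$. Embed $\F$ in the algebraically closed field $\K=\bigcup_n\C(\!(\hbar^{1/n})\!)$. Let $q^{1/2}$ be the square root of $q$ with constant term $1$.

Let $(c_{ij})_{i,j\in\I}$ be the Cartan matrix of $\g$, and let $Q$ be the root lattice. We have $(\alpha_i,\alpha_j)=d_ic_{ij}$, with $d_i=1$ for short roots. Put $q_i=q^{d_i}$ and
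\[
\beta_i(x)=\frac{x-x^{-1}}{q_i-q_i^{-1}},\qquad [r]_i=\beta_i(q_i^r)\quad(r\in\tfrac12\Z).
\]
Note that $\beta_i(x)=\beta_i(y)$ if and only if $y=x$ or $y=-x^{-1}$.

The $\F$-algebra $\U$ has the usual generators $E_i,F_i$ and $K_\mu$ $(\mu\in Q)$, with $K_i=K_{\alpha_i}$ and
\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i .
\]
We write $V(\lambda)$ for the simple $\U$-module of highest weight $\lambda$, and $T_w$ for Lusztig's operator $T''_{w,+1}$ \cite{Lu94}.

\subsection{Quantum symmetric pairs}
Fix a Satake diagram $(\I=\wI\cup\bI,\tau)$ with $\wI\ne\varnothing$. Let $\U_\bullet$ be the quantum group of $\bI$ and $\bw$ the longest element of its Weyl group. Set $\theta=-\bw\tau$, and let $Q^\theta\subset Q$ be the fixed sublattice. The algebra $\Ui$ is generated by $\U_\bullet$, the $K_\mu$ with $\mu\in Q^\theta$, and
\[
B_i=F_i+\vs_iT_{\bw}(E_{\tau i})K_i^{-1}\qquad(i\in\wI).
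\]
We set $B_j=F_j$ for $j\in\bI$, and write $\U^{\imath0}$ for the span of the $K_\mu$, $\mu\in Q^\theta$. By the \emph{generators} of $\Ui$ we mean the $B_i$ $(i\in\I)$, the $E_j$ $(j\in\bI)$ and these $K_\mu$.

We fix parameters $\vs_i\in\C^\times q^\Z$, admissible and specializable as in \cite[\S5, \S10]{Ko14}, up to a torus automorphism. In particular $\vs_i=\vs_{\tau i}$ if $c_{i,\tau i}=0$ and $\bI=\varnothing$. We normalize $\vs_i=q_i^{-1}$ at split vertices. By \cite[Proposition 5.2 and its proof]{Ko14}, $\Ui$ is a right coideal and
\begin{equation}\label{eq:cop}
\Delta(B_i)-B_i\otimes K_i^{-1}\in\U_\bullet^+\U^{\imath0}\otimes\U .
\end{equation}
So $M\otimes V$ is a $\Ui$-module for a $\Ui$-module $M$ and a $\U$-module $V$.

All generators are weight vectors for $\U^{\imath0}$. The weight of $B_i$ is trivial exactly when $i$ is split. In that case $B_i$ also commutes with $\U_\bullet$.

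If $\fk$ is semisimple, Araki's list \cite{Ar62} shows the following.
\begin{itemize}
\item[(S1)] If $\tau i\neq i$ for some $i\in\wI$, then $c_{i,\tau i}=0$ and $\bI=\varnothing$. Hence $Q^\theta$ is spanned by the $\alpha_j$ $(j\in\bI)$ and the $\alpha_i-\alpha_{\tau i}$ $(i\in\wI)$.
\item[(S2)] The split vertices, if there are any, form a connected diagram. Each split vertex $j$ has a split neighbor $i$ with $c_{ij}$ odd.
\item[(S3)] If there is a split vertex, then either all $d_i$ are odd, or the type is BI or FI.
\end{itemize}

\subsection{Specialization}
Let $A$ be the localization of $\C[q]$ at $q=1$. Let $\U_A$ be the $A$-algebra generated by $E_i$, $F_i$, $K_\mu$ and $(K_\mu-1)/\hbar$. It has a triangular decomposition $\U_A^+\otimes\U_A^0\otimes\U_A^-$, and $\U_A/\hbar\U_A=U(\g)$. Define $\U^+_{\bullet,A}$ and $\U^{\imath0}_A$ in the same way, and put $\Ui_A=\Ui\cap\U_A$.

For a word $J$ in $\I$, let $F_J$ and $B_J$ be the corresponding monomials. Choose a set $\mathcal J$ of words such that the $F_J$, $J\in\mathcal J$, form an $A$-basis of $\U_A^-$. We filter $\U=\U^+\U^0\U^-$ by the degree in the $F_i$.

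\begin{lemma}\label{lem:form}
\begin{itemize}
\item[(1)] The elements of $\Ui_A$ of degree $\le r$ are the sums $\sum u_JB_J$ over $J\in\mathcal J$ with $|J|\le r$, where $u_J\in\U^+_{\bullet,A}\U^{\imath0}_A$.
\item[(2)] We have $\Ui_A/\hbar\Ui_A\cong U(\fk)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[Proposition 6.2]{Ko14}, the $B_J$ $(J\in\mathcal J)$ form a basis of $\Ui$ as a left $\U^+_\bullet\U^{\imath0}$-module. Since $B_J=F_J+(\text{terms of lower degree})$, the top degree part of $\sum u_JB_J$ is $\sum u_JF_J$, summed over the longest words that occur. If the element lies in $\U_A$, these $u_J$ lie in $\U_A^+\U_A^0\cap\U^+_\bullet\U^{\imath0}$. This intersection equals $\U^+_{\bullet,A}\U^{\imath0}_A$, because $Q^\theta$ is a direct summand of $Q$. Now (1) follows by induction on $r$.

We have $\Ui_A\cap\hbar\U_A=\hbar\Ui_A$, so $\Ui_A/\hbar\Ui_A$ embeds in $U(\g)$. The image is $U(\fk)$ by \cite[Theorem 10.8]{Ko14}.
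\end{proof}

\begin{lemma}\label{lem:lift}
Let $V$ be a finite-dimensional $\fk$-module with $H^2(\fk,\End V)=0$. Then $V$ lifts to a $\Ui_A$-module $V[\![\hbar]\!]$.
\end{lemma}

\begin{proof}
The algebra $\Ui_A$ is flat over $A$. Hence the obstruction to lifting an action from $V[\hbar]/(\hbar^n)$ to $V[\hbar]/(\hbar^{n+1})$ lies in $\mathrm{Ext}^2_{U(\fk)}(V,V)=H^2(\fk,\End V)$.
\end{proof}

\section{Main results}\label{sec:main}
From now on, $\Ui$-modules are finite-dimensional unless stated otherwise.

\subsection{Classical modules}

\begin{definition}\label{def:cl}
Let $M$ be a $\Ui$-module and $i$ a split vertex.
\begin{itemize}
\item[(1)] $M$ is \emph{classical at $i$} if all eigenvalues of $B_i$ have the form $[r]_i$ with $r\in\frac12\Z$.
\item[(2)] $M$ is \emph{nonclassical at $i$} if all eigenvalues of $B_i$ have the form $\beta_i(\pm\ii q_i^r)$ with $r\in\frac12+\Z$.
\item[(3)] $M$ is \emph{classical} if it is classical at every split vertex, and each $K_\mu$ $(\mu\in Q^\theta)$ is diagonalizable with eigenvalues in $q^\Z$.
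\end{itemize}
\end{definition}

The eigenvalues in (1) specialize to $r$ at $q=1$. Those in (2) have a pole there.

\begin{theorem}\label{thm:B}
Let $\fk$ be semisimple. Every classical module is semisimple. For each dominant integral weight $\lambda$ of $\fk$ there is a unique simple classical module $L(\lambda)$ which specializes to the simple $\fk$-module of highest weight $\lambda$. Every simple classical module arises in this way.
\end{theorem}

The proof is given in Section~\ref{sec:cl}, where the specialization is also defined.

\subsection{All modules}
A \emph{rescaling} is an automorphism of $\Ui$ which multiplies each generator by a complex number. Two modules are \emph{equivalent} if one is isomorphic to the pullback of the other by a rescaling. In Section~\ref{sec:noncl} we define an operation $M\mapsto M^\flat$ on modules when all $d_i$ are odd. For genuine $\lambda$, let $L^\flat(\lambda)$ be any simple summand of $L(\lambda)^\flat$.

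\begin{theorem}\label{thm:C}
Let $\fk$ be semisimple, and exclude types {\rm BI} and {\rm FI}.
\begin{itemize}
\item[(1)] Every $\Ui$-module is semisimple.
\item[(2)] Every simple module is equivalent either to some $L(\lambda)$ or to some $L^\flat(\lambda)$ with $\lambda$ genuine, and not to both.
\item[(3)] $L^\flat(\lambda)$ and $L^\flat(\mu)$ are equivalent if and only if $L(\lambda)$ and $L(\mu)$ are.
\end{itemize}
\end{theorem}

\begin{proof}
Let $M$ be indecomposable. By (S3) and Proposition~\ref{prop:dich}, $M$ is either equivalent to a classical module or nonclassical at all split vertices. In the first case $M$ is simple by Theorem~\ref{thm:B}.

In the second case there are split vertices, so all $d_i$ are odd. By Proposition~\ref{prop:flat}(1), $M^\flat$ is classical at all split vertices. Its indecomposable summands thus fall under the first case, and $M^\flat$ is semisimple. Then $M$ is semisimple by Proposition~\ref{prop:flat}(2). This proves (1).

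The two cases are disjoint, since rescaling does not remove a pole at $q=1$. If there are no split vertices, we are done. Otherwise $\flat$ permutes the equivalence classes of simple modules, by Proposition~\ref{prop:flat}(3). By part (1) of that proposition, the classes sent to nonclassical ones are exactly those of the $L(\lambda)$ with $\lambda$ genuine. This proves (2) and (3).
\end{proof}

\begin{remark}
Each equivalence class in Theorem~\ref{thm:C} contains only finitely many isomorphism classes. Indeed, rescalings form an algebraic group, and its identity component fixes the isomorphism class of any module without self-extensions.
\end{remark}

\begin{theorem}\label{thm:A}
All $\Ui$-modules are semisimple if and only if $\fk$ is semisimple and the type is not {\rm BI} or {\rm FI}.
\end{theorem}

\begin{proof}
Sufficiency is Theorem~\ref{thm:C}(1). Necessity follows from Proposition~\ref{prop:family} if $\fk$ has a center or the type is split BI. It follows from Proposition~\ref{prop:BI} in the remaining cases of type BI, and from Proposition~\ref{prop:FI} in type FI.
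\end{proof}

\section{Root vectors and eigenvalues}\label{sec:eig}
Everything in this section holds over $\K$ as well as over $\F$.

\subsection{Rank one}
Let $i$ be split. Then $\Delta(B_i)=B_i\otimes K_i^{-1}+1\otimes B_i$. Let $V_a$ be the $(a+1)$-dimensional simple module of type 1 for the copy of $\U_{q_i}(\mathfrak{sl}_2)$ at $i$. Choose a basis $e_+$, $e_-=F_ie_+$ of $V_1$. Our normalization of $\vs_i$ gives $B_ie_\pm=e_\mp$.

If $B_iu=\beta_i(x)u$, then direct calculation gives
\begin{equation}\label{eq:two}
\begin{split}
B_i\big(u\otimes(e_++xe_-)\big)&=\beta_i(xq_i)\;u\otimes(e_++xe_-),\\
B_i\big(u\otimes(e_+-x^{-1}e_-)\big)&=\beta_i(xq_i^{-1})\;u\otimes(e_+-x^{-1}e_-).
\end{split}
\end{equation}
For $x^2\ne-1$ these two vectors are independent, and their eigenvalues are distinct.

\begin{lemma}\label{lem:rk1}
The characteristic polynomial of $\beta_i(x)K_i^{-1}+B_i$ on $V_a$ is
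\[
p_{i,a,x}(t)=\prod_{k=0}^a\big(t-\beta_i(xq_i^{a-2k})\big).
\]
\end{lemma}

\begin{proof}
We may take $x$ to be an indeterminate. Embed $V_a$ in $V_1^{\otimes a}$. By \eqref{eq:two} the operator is diagonalizable, with eigenvalues among the $a+1$ listed. It is tridiagonal with nonzero off-diagonal entries, so its eigenspaces are one-dimensional. Hence each listed value occurs once.
\end{proof}

\subsection{The recursion for root vectors}
Let $i$ be split, let $j\in\wI\setminus\{i\}$, and put $a=-c_{ij}$. Following \cite[Definition 4.1]{Zh23}, define $b^\pm_m=b^\pm_{i,j;m}$ by
\[
b^\pm_{-1}=0,\qquad b_0^-=F_j,\qquad b_0^+=\vs_jT_{\bw}(E_{\tau j})K_j^{-1},
\]
and
\begin{equation}\label{eq:rec}
[m+1]_i\,b^\pm_{m+1}=B_ib^\pm_m-q_i^{a-2m}b^\pm_mB_i-[a-m+1]_i\,q_i^{a-2m+1}b^\pm_{m-1}.
\end{equation}
This is the recursion of \cite{Zh23} with the central element $\widetilde k_i$ specialized to $q_i^{-1}$. The root vectors are $b_{i,j;m}=b_m^-+b_m^+$, so $b_{i,j;0}=B_j$.

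By \cite[Propositions 4.7--4.8]{Zh23}, the half $b_m^-$ is conjugate under the rank one quasi $K$-matrix to Lusztig's root vector $y_{i,j;m}\in\U^-$. The half $b_m^+$ is a scalar multiple of $T_{\bw}(x_{i,\tau j;m})K_j^{-1}K_i^{-m}$, where $x_{i,\tau j;m}\in\U^+$ is again Lusztig's root vector. For $m=a+1$, both $y_{i,j;m}$ and $x_{i,\tau j;m}$ are Serre relators. Therefore
\begin{equation}\label{eq:serre}
b_{i,j;a+1}=0 .
\end{equation}

\begin{proposition}\label{prop:shift}
On any $\Ui$-module, $B_j$ maps the generalized eigenspace of $B_i$ for $\beta_i(x)$ into the sum of the generalized eigenspaces for $\beta_i(xq_i^{a-2k})$, $0\le k\le a$.
\end{proposition}

\begin{proof}
Let $\mathsf L$ and $\mathsf R$ denote left and right multiplication by $B_i$. By \eqref{eq:rec} we have $[m]_i!\,b_{i,j;m}=D_m(\mathsf L,\mathsf R)B_j$, where $D_{-1}=0$, $D_0=1$ and
\[
D_{m+1}(s,t)=(s-q_i^{a-2m}t)D_m(s,t)-[m]_i[a-m+1]_i\,q_i^{a-2m+1}D_{m-1}(s,t).
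\]
Order a weight basis of $V_a$ by increasing weight. The matrix of $tK_i^{-1}+B_i$ is tridiagonal with diagonal entries $q_i^{a-2m}t$. The products of its opposite off-diagonal entries are $[m]_i[a-m+1]_iq_i^{a-2m+1}$. So $D_{a+1}$ is its characteristic polynomial, and Lemma~\ref{lem:rk1} gives
\begin{equation}\label{eq:D}
D_{a+1}(s,\beta_i(x))=p_{i,a,x}(s).
\end{equation}

Consider the block of $B_j$ from the generalized eigenspace for $\beta_i(x)$ to the one for $s$. By \eqref{eq:serre} it is killed by $D_{a+1}(\mathsf L,\mathsf R)$. This operator is invertible on such blocks unless $p_{i,a,x}(s)=0$.
\end{proof}

\subsection{Characters in split type}
In this subsection all vertices are split. Then \eqref{eq:serre} is a set of defining relations for $\Ui$; see \cite[Theorem 7.1]{Ko14} and \cite{CLW21}.

\begin{lemma}\label{lem:char}
Let $x_i\in\F^\times$ for $i\in\I$. Suppose that whenever $c_{ij}$ is odd, either $\beta_j(x_j)=0$ or $x_i=\ii q_i^{1/2}$. Then $\chi(B_i)=\beta_i(x_i)$ defines a character of $\Ui$.
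\end{lemma}

\begin{proof}
By \eqref{eq:D} we need $p_{i,a,x_i}(\beta_i(x_i))\,\chi(B_j)=0$ for $a=-c_{ij}$. The first factor vanishes if $a$ is even. It also vanishes if $a$ is odd and $x_i=\ii q_i^{1/2}$, because then $x_iq_i^{-1}=-x_i^{-1}$.
\end{proof}

\begin{lemma}\label{lem:pres}
Let $\chi$ be a character with $\chi(B_i)=\beta_i(x_i)$, and let $\lambda=\sum\lambda_i\omega_i$ be a dominant weight of $\g$. Then
\[
\chi\otimes V(\lambda)\cong\Ui\Big/\sum_i\Ui\,p_{i,\lambda_i,x_i}(B_i).
\]
\end{lemma}

\begin{proof}
Let $\eta$ be the highest weight vector of a Verma module. In the tensor product of $\chi$ with this module, $B_J\eta$ equals $F_J\eta$ plus terms of higher weight. So the tensor product is a free $\Ui$-module on $\eta$.

Apply this to the Verma module of weight $\lambda$ and to its Verma submodules generated by the $F_i^{\lambda_i+1}\eta$. We find that $\chi\otimes V(\lambda)=\Ui\eta/\sum_i\Ui F_i^{\lambda_i+1}\eta$. Finally, $F_i^{\lambda_i+1}\eta=p(B_i)\eta$ for a monic polynomial $p$ of degree $\lambda_i+1$. It kills the cyclic vector of $\chi\otimes V_{\lambda_i}$, so $p=p_{i,\lambda_i,x_i}$ by Lemma~\ref{lem:rk1}.
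\end{proof}

\subsection{The dichotomy}
We return to a general Satake diagram.

\begin{proposition}\label{prop:dich}
Let $\fk$ be semisimple and let $M$ be an indecomposable $\Ui$-module.
\begin{itemize}
\item[(1)] Each $K_\mu$ $(\mu\in Q^\theta)$ is diagonalizable with eigenvalues in $\pm q^\Z$. All signs can be made positive by a rescaling which fixes the split $B_i$.
\item[(2)] Either $M$ is classical at every split vertex, or it is nonclassical at some split vertex.
\item[(3)] If all $d_i$ are odd and $M$ is nonclassical at one split vertex, then it is nonclassical at all of them.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Let $i\in\wI$ with $\tau i\ne i$, and put $k_i=K_iK_{\tau i}^{-1}$. By (S1), the elements $\vs_i^{-1}B_{\tau i}$, $B_i$, $k_i^{\pm1}$ satisfy the relations of $\U_{q_i}(\mathfrak{sl}_2)$. So do $E_j,F_j,K_j^{\pm1}$ for $j\in\bI$. Thus the first assertion follows from (S1) and the representation theory of $\U_{q_i}(\mathfrak{sl}_2)$.

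The generators change the eigenvalues of $K_\mu$ by powers of $q$, so each sign is constant on $M$. For $\sigma\in\{\pm1\}^\I$, the automorphism $E_i\mapsto E_i$, $F_i\mapsto\sigma_iF_i$, $K_i\mapsto\sigma_iK_i$ of $\U$ sends $B_i$ to $\sigma_iB_i$. A suitable $\sigma$, trivial at split vertices, makes all signs positive.

(2)--(3) Let $i$ be split. By Proposition~\ref{prop:shift} and indecomposability, the eigenvalues of $B_i$ lie in $\beta_i(\Omega_i)$ for a single set
\[
\Omega_i=xq_i^\Z\cup(-x^{-1})q_i^\Z .
\]
Suppose that $M$ is not nonclassical at $i$. Then $-x^{-1}$ is not an odd power of $q_i$ times $x$. Hence there is a function $\epsilon:\Omega_i\to\{\pm1\}$ with
\[
\epsilon(q_iy)=-\epsilon(y),\qquad \epsilon(-y^{-1})=\epsilon(y).
\]
Let $P$ act by $\epsilon(y)$ on the generalized eigenspace of $B_i$ for $\beta_i(y)$. Proposition~\ref{prop:shift} gives $PB_jP^{-1}=(-1)^{c_{ij}}B_j$ for $j\in\wI\setminus\{i\}$.

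Now let $j$ be split with $c_{ij}$ odd. Then $B_j$ is conjugate to $-B_j$, so $\Omega_j$ contains a pair $y,-y$. Since $-y\notin yq_j^\Z$, we get $-y\in-y^{-1}q_j^\Z$, that is, $y^2\in q_j^\Z$. Hence $M$ is classical at $j$.

Together with (S2), this proves (2). If all $d_i$ are odd, then $c_{ij}$ is odd for every edge, and (3) follows because the split vertices are connected.
\end{proof}

\section{Classical modules}\label{sec:cl}

\subsection{Existence of lattices}
A classical module over $\K$ comes from a module $M$ over $\C(\!(t)\!)$, where $t=\hbar^{1/n}$ for some $n$. Put $\cO=\C[\![t]\!]$, and let $R$ be the image of $\cO\otimes_A\Ui_A$ in $\End M$.

\begin{proposition}\label{prop:order}
The algebra $R$ is a finitely generated $\cO$-module.
\end{proposition}

\begin{proof}
Let $R_r$ be the $\cO$-span of the images of the elements of $\Ui_A$ of degree $\le r$. The algebra $\U^{\imath0}_A$ has finitely many commuting generators, and their eigenvalues lie in $\cO$. Only finitely many weight spaces of $\U^+_{\bullet,A}$ act nontrivially. So each $R_r$ is finitely generated, by Lemma~\ref{lem:form}(1).

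If $i\in\I$ is not split, then $B_i$ has nontrivial weight and is nilpotent on $M$. If $i$ is split, its eigenvalues lie in $\cO$. Hence there is an $N$ such that
\begin{equation}\label{eq:monic}
B_i^N\in\sum_{k<N}\cO B_i^k\quad\text{on }M,\qquad\text{for all }i\in\I .
\end{equation}

The graded $A$-module $\U_A^-/\sum_i\U_A^-F_i^N$ has finitely generated components. Its reduction modulo $\hbar$ is the simple $\g$-module of highest weight $(N-1)\rho$, which is finite-dimensional. By Nakayama's lemma, its components of large degree vanish.

So for a word $J$ of large length $r$ we can write $F_J=\sum c_{J',i}F_{J'}F_i^N$, with $c_{J',i}\in A$ and $|J'|=r-N$. The element $B_J-\sum c_{J',i}B_{J'}B_i^N$ of $\Ui_A$ then has degree less than $r$. By \eqref{eq:monic}, each $B_{J'}B_i^N$ acts by an element of $R_{r-1}$. Hence $R_r=R_{r-1}$ for all large $r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
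We first work over $\K$. By Lemma~\ref{lem:form}(2) and Proposition~\ref{prop:order}, $R/tR$ is a finite-dimensional quotient of $U(\fk)$. By Weyl's theorem it is a product of matrix algebras over $\C$. Since $R$ is free over the complete ring $\cO$, we can lift matrix units, and we obtain
\[
R\cong\prod_s\mathrm{Mat}_{n_s}(\cO).
\]
Thus $M$ is semisimple. Each simple summand has an $R$-stable lattice $\cO^{n_s}$, whose reduction modulo $t$ is a simple $\fk$-module. This is its \emph{specialization}. Applying the argument to a direct sum, we see that non-isomorphic simple classical modules have non-isomorphic specializations.

Conversely, let $V$ be a finite-dimensional simple $\fk$-module. By Whitehead's lemma and Lemma~\ref{lem:lift}, it lifts to $V[\![\hbar]\!]$. Let $L$ be the resulting module over $\K$. The eigenvalues of the $B_i$ on $L$ have no pole, and $K_\mu\equiv1$ modulo $\hbar$. By Proposition~\ref{prop:dich}(1)--(2), $L$ is classical. By the previous paragraph it is simple, with specialization $V$.

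It remains to descend to $\F$. A module over $\F$ is semisimple if its extension to $\K$ is. A self-extension of $L$ is classical by Proposition~\ref{prop:dich}(1), so it splits. Hence the isomorphism class of $L$ is open in the variety of representations of $\Ui$ of dimension $\dim V$. This variety is defined over $\F$, so the class contains an $\F$-point. Such a point is unique up to isomorphism, since modules that become isomorphic over $\K$ are isomorphic over $\F$. \qed

\section{Nonclassical modules}\label{sec:noncl}
In this section $\fk$ is semisimple and all $d_i$ are odd. Fix an automorphism $\varphi$ of $\F$ over $\C$ with $\varphi(q)=-q$.

\subsection{Exchanging $q$ and $-q$}

\begin{lemma}\label{lem:Phi}
There exist a finite-dimensional complex vector space $S$, a finite group $G\subset GL(S)$ spanning $\End S$ whose elements commute up to sign, and a $\varphi$-semilinear algebra homomorphism $\Phi:\Ui\to\Ui\otimes_\C\End S$ with the following properties.
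\begin{itemize}
\item[(1)] For each generator $x$ we have $\Phi(x)=c_x\,x\otimes g_x$, with $c_x\in\C^\times$ and $g_x\in G$. If $x=B_i$ with $i$ split, then $c_x=-1$ and $g_x^2=1$.
\item[(2)] For each $g\in G$ there is a rescaling $\sigma_g$ such that $g\Phi(y)g^{-1}=\Phi(\sigma_gy)$ for all $y\in\Ui$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the complex algebra generated by $\mathsf a_i,\mathsf b_i$ $(i\in\I)$, subject to
\[
\mathsf a_i^2=\mathsf b_i^2=1,\quad \mathsf a_i\mathsf b_j=\mathsf b_j\mathsf a_i,\quad
\mathsf a_i\mathsf a_j=(-1)^{c_{ij}}\mathsf a_j\mathsf a_i,\quad
\mathsf b_i\mathsf b_j=(-1)^{c_{ij}}\mathsf b_j\mathsf b_i .
\]
Note that $c_{ij}\equiv(\alpha_i,\alpha_j)$ modulo $2$. For $\mu\in Q$, let $\mathsf a_\mu$ and $\mathsf b_\mu$ be the corresponding monomials. They are defined up to sign and depend only on $\mu$ modulo $2Q$.

There is a $\varphi$-semilinear homomorphism $\Psi:\U\to\U\otimes\mathcal C$ with
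\[
E_i\mapsto E_i\otimes\mathsf a_i,\qquad F_i\mapsto-F_i\otimes\mathsf b_i,\qquad K_i\mapsto K_i\otimes\mathsf a_i\mathsf b_i .
\]
The relations involving $K_i$ or $[E_i,F_j]$ are immediate from $\varphi(q_i)=-q_i$. Consider the $k$-th term of a Serre relation, and put $n=1-c_{ij}$. The Gaussian binomial changes by $(-1)^{k(n-k)}$, and reordering in $\mathcal C$ gives $(-1)^{k(n-1)}$. These two signs cancel.

If $y\in\U^+$ and $\Psi(y)=y'\otimes\mathsf a_\mu$, then $\Psi(\ad(E_j)y)=\ad(E_j)y'\otimes\mathsf a_j\mathsf a_\mu$. The element $T_{\bw}(E_{\tau i})$ is obtained from $E_{\tau i}$ by applying operators $\ad(E_j^{(n)})$ with $j\in\bI$; see \cite[\S6.3]{Zh23}. Since $\varphi(\vs_i)=\pm\vs_i$, it follows that
\[
\Psi(B_i)=-\big(F_i\otimes1+\vs_iT_{\bw}(E_{\tau i})K_i^{-1}\otimes z_i\big)(1\otimes\mathsf b_i),
\qquad z_i=\pm\mathsf a_{\alpha_i-\theta\alpha_i}.
\]
For split $i$ we have $z_i=1$, because $\varphi(\vs_i)=-\vs_i$. By (S1), we have $z_i=z_{\tau i}$ for all $i\in\wI$.

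Let $\mathcal C'$ be the span of the $\mathsf a_\mu\mathsf b_\nu$ with $\mu\in Q^\theta$ and $\nu\in Q$. It contains $z_i$, since $\alpha_i-\theta\alpha_i\equiv\alpha_i+\theta\alpha_i$ modulo $2Q$. The element $z_i$ is central in $\mathcal C'$, since $\alpha_i-\theta\alpha_i$ is orthogonal to $Q^\theta$. Let $S$ be a simple $\mathcal C'$-module, and let $G$ be the image of the group of signed monomials. Then $z_i$ acts on $S$ by a scalar $\zeta_i$.

Choose $t_i=t_{\tau i}\in\C^\times$ with $t_i^2\zeta_i=1$ for $i\in\wI$, and with $t_i=1$ at black and at split vertices. Let $\Phi$ be the restriction of $\Psi$ to $\Ui$, followed by the map $\mathcal C'\to\End S$ and by the automorphism $E_i\mapsto t_iE_i$, $F_i\mapsto t_i^{-1}F_i$ of $\U$. Then $\Phi(B_i)=-t_i^{-1}B_i\otimes\mathsf b_i$, and (1) follows.

Conjugation by $\mathsf a_\mu\mathsf b_\nu$ corresponds to the automorphism of $\U$ which multiplies $E_i,F_i,K_i$ by $(-1)^{(\mu,\alpha_i)}$, $(-1)^{(\nu,\alpha_i)}$, $(-1)^{(\mu+\nu,\alpha_i)}$, respectively. For $\mu\in Q^\theta$ it multiplies both halves of $B_i$ by $(-1)^{(\nu,\alpha_i)}$. This proves (2).
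\end{proof}

\subsection{The operation $\flat$}
For a $\Ui$-module $M$, let $M^\flat$ be the pullback of $M\otimes_\C S$ along $\Phi$. In particular, $c\in\F$ acts on $M^\flat$ through $\varphi(c)$.

\begin{proposition}\label{prop:flat}
\begin{itemize}
\item[(1)] Let $i$ be split. If the eigenvalues of $B_i$ on $M$ are of the form $[r]_i$ with $r\in\Z$, the same holds for $M^\flat$. If they are of the form $[r]_i$ with $r\in\frac12+\Z$, then $M^\flat$ is nonclassical at $i$. If $M$ is nonclassical at $i$, then $M^\flat$ is classical at $i$.
\item[(2)] If $M^\flat$ is semisimple, then so is $M$.
\item[(3)] If $M$ is simple, then $M^\flat$ is a direct sum of mutually equivalent simple modules. The resulting map on equivalence classes of simple modules is a bijection.
\end{itemize}
\end{proposition}

\begin{proof}
(1) The eigenvalues of $B_i$ on $M^\flat$ have the form $\pm\varphi^{-1}(s)$, where $s$ is an eigenvalue on $M$. The claim follows from $\varphi^{-1}(q_i^{1/2})=\pm\ii q_i^{1/2}$.

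(2) Let $R$ and $R^\flat$ be the images of $\Ui$ in $\End M$ and in $\End(M\otimes S)$. By Lemma~\ref{lem:Phi}, the group $G$ normalizes $R^\flat$, and together they generate $R\otimes\End S$. So $R\otimes\End S$ is a quotient of the skew group algebra $R^\flat\rtimes G$. If $R^\flat$ is semisimple, Maschke's theorem shows that $R$ is semisimple.

(3) If $M$ is simple, then $M\otimes S$ is simple over $R^\flat\rtimes G$. It is therefore the sum of the translates $gZ$ of any simple $R^\flat$-submodule $Z$. These are equivalent by Lemma~\ref{lem:Phi}(2). Every rescaling $\sigma$ satisfies $(\sigma\otimes1)\Phi=\Phi\sigma$, so we get a map on equivalence classes.

Applying $\Phi$ twice sends a generator $x$ to $c_x^2\,x\otimes g_x\otimes g_x$. The operators $g_x\otimes g_x$ commute and have finite order, so $S\otimes S$ is a sum of common eigenlines. Let $\psi$ be the automorphism of $\Ui$ which fixes the generators and acts on scalars by $\varphi^2$. It exists because $\Ui$ is defined over $\C(q)$. Then $(M^\flat)^\flat$ is a sum of modules equivalent to the pullback of $M$ by $\psi$. So the square of our map is a bijection, and hence so is the map itself.
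\end{proof}

\section{Non-semisimple modules}\label{sec:fail}

\subsection{Families of characters}

\begin{proposition}\label{prop:family}
If $\fk$ is not semisimple, or if the type is split {\rm BI}, then $\Ui$ has a non-semisimple module of dimension $2$.
\end{proposition}

\begin{proof}
We show that $\Ui$ has infinitely many characters over $\K$. If $\fk$ is not semisimple, its center is one-dimensional, so $H^2(\fk,\C)=0$. By Lemma~\ref{lem:lift}, each of the infinitely many characters of $\fk$ lifts. In split type $B_n$, apply Lemma~\ref{lem:char} with $x_i=\ii q$ at the long vertices and $x_n$ arbitrary. This is allowed because $c_{n,n-1}=-2$.

Hence the variety of characters has positive dimension, and it has a nonzero tangent vector at some $\F$-point. This vector gives a non-split self-extension.
\end{proof}

\subsection{Type BI}
Let $\g$ be of type $B_n$, with $\wI=\{1,\dots,p\}$ and $3\le p\le n-1$. Put $m=2(n-p)+1$ and $v=q^2$. The split vertices are $1,\dots,p-1$. Their generators generate the split $\imath$quantum group $\mathbf B\subset\Ui$ of type $A_{p-1}$, with quantum parameter $v$.

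The vector representation is $V=V^+\oplus V^0\oplus V^-$. Here $V^0$ is the $m$-dimensional vector representation of $\U_\bullet$, and $\U_\bullet$ acts trivially on $V^\pm$. Choose vectors $w_{\pm a}$ of weights $\pm\varepsilon_a$, for $1\le a\le p+1$, such that
\[
F_aw_a=w_{a+1},\qquad F_aw_{-a-1}=w_{-a}\qquad(a\le p).
\]
Then $w_{\pm1},\dots,w_{\pm p}$ is a basis of $V^\pm$, and $w_{\pm(p+1)}\in V^0$. The generator $B_p$ kills $w_{\pm a}$ for $a<p$, and
\begin{equation}\label{eq:Bp}
B_pw_p=w_{p+1},\qquad B_pw_{-p}=\kappa w_{p+1},\qquad B_pw_{-p-1}=w_{-p}+\kappa'w_p .
\end{equation}
The nonzero scalars $\kappa,\kappa'$ come from the half $\vs_pT_{\bw}(E_p)K_p^{-1}$. We claim that
\begin{equation}\label{eq:kappa}
\kappa=v^m\kappa' .
\end{equation}

Indeed, $T_{\bw}$ fixes $V^\pm$ pointwise. By \cite[Proposition 5.2.2]{Lu94}, $T_{\bw}^2$ acts on $w_{p+1}$ by the scalar
\[
(-1)^{\langle2\rho_\bullet^\vee,\varepsilon_{p+1}\rangle}q^{(2\rho_\bullet,\varepsilon_{p+1})}=v^{m-2},
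\]
where $\rho_\bullet$ and $\rho^\vee_\bullet$ are the half sums of the positive roots and coroots of $\bI$. Write $T_{\bw}w_{-p-1}=c\,w_{p+1}$. Then $T_{\bw}(E_p)=T_{\bw}E_pT_{\bw}^{-1}$ sends $w_{-p}$ to $c\,w_{p+1}$, and it sends $w_{-p-1}$ to $c\,v^{2-m}w_p$. Finally, $K_p^{-1}$ acts on $w_{-p}$ by $v$ and on $w_{-p-1}$ by $v^{-1}$. This gives \eqref{eq:kappa}.

Call a $\Ui$-module $L$ \emph{horizontal} if $B_p$ acts by zero and $\U_\bullet$ acts by the counit. By \eqref{eq:cop}, the element $B_p$ and the algebra $\U_\bullet$ then act on $L\otimes V$ through the second factor.

\begin{lemma}\label{lem:hor}
\begin{itemize}
\item[(1)] If $L$ is horizontal, then $L\otimes V$ has a horizontal submodule $S$ which is isomorphic to $L\otimes V^-$ as a $\mathbf B$-module.
\item[(2)] Every $\mathbf B$-module extends to a horizontal $\Ui$-module.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Set $h_a=B_pB_{p-1}\cdots B_a$ for $1\le a\le p$. We first show that $B_p\mathbf B\subset\sum_a\mathbf Bh_a$.

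In the negative part of $\U_v(\mathfrak{sl}_p)$, consider the right ideal generated by $F_{p-1}^2$ and the $F_i$ with $i<p-1$. The quotient by it is spanned by the monomials $F_{p-1}\cdots F_a$, $1\le a\le p$. So, modulo shorter monomials, every monomial in $\mathbf B$ is a combination of monomials $B_{p-1}\cdots B_a$, $B_iy$ with $i<p-1$, and $B_{p-1}^2y$. By \eqref{eq:serre}, $B_p$ commutes with $B_i$ for $i<p-1$, and $B_pB_{p-1}^2\in\mathbf BB_pB_{p-1}+\mathbf BB_p$. The inclusion follows by induction on the length.

Let $N=L\otimes(V^+\oplus V^-)$, and let $S$ be the common kernel of the $h_a$ on $N$. By the inclusion just proved, $S=\{z\in N\mid B_p\mathbf Bz=0\}$. So $S$ is a horizontal submodule. Each $h_a$ maps $N$ into $L\otimes w_{p+1}$, whence $\dim S\ge p\dim L$.

If $z=\sum_{b\le a}u_b\otimes w_b\in L\otimes V^+$, then $h_az=u_a\otimes w_{p+1}$. Therefore $S\cap(L\otimes V^+)=0$, and the projection $S\to L\otimes V^-$ is an isomorphism of $\mathbf B$-modules.

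(2) Start from the trivial module. By (1), every $(V^-)^{\otimes k}$ extends to a horizontal module. These modules are jointly faithful for $\U_v(\mathfrak{sl}_p)$, hence for $\mathbf B$. So there is a homomorphism $\Ui\to\mathbf B$ which is the identity on $\mathbf B$, kills $B_p$, and is the counit on $\U_\bullet$.
\end{proof}

Let $\chi$ be the character of $\mathbf B$ with $x_i=\ii v^{1/2}$ for all $i$, given by Lemma~\ref{lem:char}. Let $L$ be the horizontal extension of the $\mathbf B$-module $\chi\otimes(V^+)^{\otimes(m-1)/2}$.

\begin{proposition}\label{prop:BI}
The module $M=L\otimes V$ is not semisimple.
\end{proposition}

\begin{proof}
Write $\beta=\beta_{p-1}$ and $x=\ii v^{m/2}$. By \eqref{eq:kappa}, $x^2=-\kappa/\kappa'$. By \eqref{eq:two}, $B_{p-1}$ is diagonalizable on $L$ and on $M$. Its eigenvalues on $L$ are the $\beta(\ii v^r)$ with $r=\frac12,\frac32,\dots,\frac m2$. Let $L'\ne0$ be the eigenspace for $\beta(x)$. The eigenspace of $M$ for $\beta(xv)$ is
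\[
M'=L'\otimes t_+\oplus L'\otimes t_-,\qquad t_+=w_{p-1}+xw_p,\quad t_-=w_{-p}+xw_{-p+1}.
\]
By \eqref{eq:Bp}, the kernel of $B_p$ on $M'$ is $L'\otimes(\kappa t_+-xt_-)$. Let $S$ be as in Lemma~\ref{lem:hor}. Then $S\cap M'$ is contained in this kernel and has dimension $\dim L'$. Hence
\[
L'\otimes(\kappa t_+-xt_-)\subset S .
\]

Let $\pi$ be the spectral projection onto $M'$, which is a polynomial in $B_{p-1}$. For $0\neq u\in L'$, formulas \eqref{eq:two} and \eqref{eq:Bp} give
\[
\pi B_p(u\otimes w_{-p-1})=\frac{u\otimes(t_-+\kappa'xt_+)}{1+x^2}
=-\frac{u\otimes(\kappa t_+-xt_-)}{x(1+x^2)} .
\]
The last equality uses $\kappa'x^2=-\kappa$. So $S\cap\Ui B_pM\neq0$.

If $S$ had a complement $S_1$, then $B_pS=0$ would give $\Ui B_pM\subset S_1$. Thus $S$ is not a direct summand.
\end{proof}

\subsection{Type FI}
Number the vertices of $F_4$ as a chain $1,2,3,4$, with $1,2$ long. Thus $q_1=q_2=q^2$ and $q_3=q_4=q$. By Lemma~\ref{lem:char} there is a character $\chi$ with
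\[
\chi(B_1)=\chi(B_2)=c:=\beta_1(\ii q),\qquad\chi(B_3)=\chi(B_4)=0 .
\]
Let $V=V(\omega_4)$. It has dimension $26$, and its nonzero weights are the short roots, each with multiplicity one.

\begin{proposition}\label{prop:FI}
The module $M=\chi\otimes V$ is not semisimple.
\end{proposition}

\begin{proof}
We identify $M$ with $V$, so that $B_i$ acts by $\chi(B_i)K_i^{-1}+F_i+q_i^{-1}E_iK_i^{-1}$. The proof has four steps.

\smallskip
\emph{Step 1. We have $\dim\End_{\Ui}M\ge3$.}
By Lemma~\ref{lem:pres}, $\Hom_{\Ui}(\chi\otimes V(\lambda),\chi)\neq0$ whenever $\lambda_3$ and $\lambda_4$ are even. Since $V$ is self-dual, $\End_{\Ui}M\cong\Hom_{\Ui}(\chi\otimes V\otimes V,\chi)$. The module $V\otimes V$ has the summands $V(0)$, $V(\omega_1)$ and $V(2\omega_4)$, and the claim follows.

\smallskip
\emph{Step 2. An idempotent of rank two.}
For $i=1,2$, the module $V$ is a sum of copies of $V_0$ and $V_1$ for the $\mathfrak{sl}_2$ at $i$. By \eqref{eq:two}, $B_i$ is diagonalizable with eigenvalues $c$ and $c'=\beta_1(\ii q^3)$. So $f_i=(B_i-c)/(c'-c)$ is an idempotent on $M$. Proposition~\ref{prop:shift} gives $f_1B_2f_1=0=f_2B_1f_2$. Equivalently,
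\begin{equation}\label{eq:TL}
f_1f_2f_1=\ell f_1,\qquad f_2f_1f_2=\ell f_2,\qquad \ell=c/(c-c')\ne0 .
\end{equation}

The $\mathfrak{sl}_2$ at $1$ commutes with the $\mathfrak{sl}_3$ at $\{3,4\}$. The six short roots $\mu$ with $\langle\alpha_1^\vee,\mu\rangle=1$ are the weights of two $3$-dimensional $\mathfrak{sl}_3$-modules. Hence $f_1M$ is a sum of two simple $3$-dimensional modules for $B_3,B_4$. On each of them $B_4$ has the eigenvalues $0,1,-1$.

Let $\Pi$ be the spectral projection of $B_4$ on $M$ for the eigenvalue $1$, and put $e=f_2\Pi$. Since $B_4$ commutes with $f_1$ and $f_2$, the operator $e$ is an idempotent, and \eqref{eq:TL} gives $\dim eM=2$. For the same reason, every submodule $Z\subset M$ with $f_2Z\ne0$ satisfies $eZ\ne0$.

\smallskip
\emph{Step 3. The algebra $e\Ui e$ contains an operator on $eM$ which is nonzero and nilpotent.}
The module $V$ has a nondegenerate symmetric bilinear form for which distinct weight spaces are orthogonal and $F_i$ is adjoint to $q_i^{-1}E_iK_i^{-1}$ \cite[\S19.1]{Lu94}. Thus all $B_i$, and also $e$, are self-adjoint on $M$.

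For the $\mathfrak{sl}_2$ at $3$, the module $V_2$ occurs once in $V$, and all other summands are $V_0$ or $V_1$. So $[2]_3$ is a simple eigenvalue of $B_3$. Let $y=y_++y_0+y_-$ be an eigenvector, with components of weights $\alpha_3,0,-\alpha_3$.

In $V_1\otimes V_1$ the vectors $e_\pm\otimes e_\pm$ form an orthonormal basis, and by \eqref{eq:two} the corresponding eigenvector is $(e_++e_-)\otimes(e_++qe_-)$. The form on $V_2$ is unique up to a scalar. Therefore $\langle y,y\rangle\ne0$ and
\begin{equation}\label{eq:norm}
\langle y_-,y_-\rangle=q^2\langle y_+,y_+\rangle .
\end{equation}

For the $\mathfrak{sl}_2$ at $4$, the vector $y_0$ lies in a sum of odd-dimensional simple modules, and $y_\pm$ lie in two-dimensional ones. Hence $\Pi y_0=0$ and $\Pi y_\pm=\frac12(y_\pm+B_4y_\pm)$, where $B_4y_\pm$ has weight $\pm(\alpha_3+\alpha_4)$. We also have
\[
(c'-c)f_2=c(K_2^{-1}-1)+F_2+q^{-2}E_2K_2^{-1},\qquad K_2^{-1}y_\pm=q^{\pm2}y_\pm .
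\]
The component of $ey$ of weight $\alpha_2+\alpha_3$ is a nonzero multiple of $E_2y_+$, so $ey\neq0$. On the other hand, comparing weights and using \eqref{eq:norm},
\[
\langle ey,ey\rangle=\langle y,ey\rangle
=\frac{c}{2(c'-c)}\Big((q^2-1)\langle y_+,y_+\rangle+(q^{-2}-1)\langle y_-,y_-\rangle\Big)=0 .
\]

The spectral projection $P$ onto $y$ is a polynomial in $B_3$. The operator $ePe$ sends $z$ to $\langle ey,z\rangle\langle y,y\rangle^{-1}ey$. It is nonzero and has square zero.

\smallskip
\emph{Step 4. Conclusion.}
Suppose that $M$ is a direct sum of simple modules. If $f_2$ were nonzero on two summands, then by Step 2 the space $eM$ would be a sum of two $e\Ui e$-stable lines. This contradicts Step 3. So $f_2$ is nonzero on exactly one summand.

Let $N$ be the sum of the other summands. By \eqref{eq:TL}, both $B_1$ and $B_2$ act on $N$ by $c$. As a quotient of $M$, the module $N$ is generated by a vector killed by $B_3$ and $B_4^2-1$. By Lemma~\ref{lem:pres} for type $A_2$, it is a quotient of the restriction of a $3$-dimensional $\U_q(\mathfrak{sl}_3)$-module. That restriction is simple, so $N$ is simple or zero.

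Therefore $\dim\End_{\Ui}M\le2$, contrary to Step 1.
\end{proof}

\end{document}
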